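# The computational threshold of the ferromagnetic Potts model

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $q,\Delta\ge3$, approximating the ferromagnetic $q$-state Potts partition function on graphs of maximum degree $\Delta$ is known to be #BIS-hard above the order–disorder point $\beta_c(q,\Delta)$. We prove the matching algorithmic result. For every $\beta<\beta_c(q,\Delta)$ and every such graph, the random-cluster dynamics started from the empty configuration converges in polynomial time, and this gives an FPRAS. The main step is a sharp bound on correlations, obtained by comparing the Potts model with an integer-valued height function. We also prove that, for all but finitely many pairs $(q,\Delta)$, the Potts Glauber dynamics mixes in polynomial time from every initial state, on every such graph, throughout the tree uniqueness region.

## 1. Introduction

Throughout, $G=(V,E)$ is a simple graph with $n$ vertices, $m\ge1$ edges and maximum degree at most $\Delta$, where $\Delta\ge3$. Let $\beta>0$ and $w=e^\beta-1$. The Potts measure $\mu$ gives a colouring $\sigma\in\{1,\dots,q\}^V$ the weight $e^{\beta\cdot\#\{\text{monochromatic edges}\}}$. The random-cluster measure is defined for real $q\ge1$ by
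$$\phi(\omega)=\frac{w^{|\omega|}q^{k(\omega)}}{Z},\qquad\omega\subseteq E,$$
where $k(\omega)$ counts the components, or *clusters*, of $(V,\omega)$. Edges of $\omega$ are called *open*. For integer $q$ the two models have the same partition function $Z$. Colouring the clusters uniformly and independently turns $\phi$ into $\mu$ (the Edwards–Sokal coupling).

The *Potts Glauber dynamics* resamples a uniformly chosen vertex from $\mu$ given the other vertices. The *random-cluster dynamics* resamples a uniformly chosen edge from $\phi$ given the other edges.

For $q>2$ there are two thresholds, $\beta_u<\beta_c$. The *uniqueness threshold* $\beta_u(q,\Delta)$ is the supremum of those $\beta$ for which
$$F(R):=\Big(1+\frac{w(R-1)}{R-1+q+w}\Big)^{\Delta-1}<R\qquad\text{for all }R>1.\tag{1}$$
The *order–disorder threshold* is
$$\beta_c(q,\Delta)=\log\frac{q-2}{(q-1)^{1-2/\Delta}-1}.$$
On random regular graphs the ordered phase becomes metastable at $\beta_u$ and dominant at $\beta_c$ [2, 9, 16].

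### Previous results

For $q=2$ there is an FPRAS on all graphs [22]. For integers $q\ge3$, Galanis, Štefankovič, Vigoda and Yang [16] proved that approximating $Z$ on graphs of maximum degree $\Delta$ is #BIS-hard whenever $\beta>\beta_c(q,\Delta)$.

On arbitrary graphs, algorithms were known from coupling arguments [3, 5] and from zero-freeness and cluster expansions [6, 7, 10]. They cover the uniqueness region when $q$ and $\Delta$ are both large [7], and they approach $\beta_c$ only asymptotically, for large $q$. The full range $\beta<\beta_c$ was known for random regular graphs; see Galanis and Štefankovič [15] and the references there. That paper (November 2026) records that a matching algorithm for general graphs is not known.

For the Potts Glauber dynamics on the complete graph, Cuff et al. [11] showed that rapid mixing holds exactly up to the onset of metastability. Kovchegov and Otto [23] extended the rapid mixing result to a class of mean-field models by aggregate path coupling. The bounded-degree analogue is the conjecture that mixing is rapid on all graphs for $\beta<\beta_u$. It is known for $q=2$ [25]. Blanca, Gheissari, Park and Zhang [4] recently proved it for random regular graphs, and note that it is open on general graphs for $q\ge3$.

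### New results

**Theorem 1.** *Fix a real $q\ge3$, an integer $\Delta\ge3$ and $0<\beta<\beta_c(q,\Delta)$. There is $C=C(q,\Delta,\beta)$ such that, for every graph of maximum degree at most $\Delta$ and every $0<\varepsilon\le1/2$, the random-cluster dynamics started from $\omega=\emptyset$ is within total variation distance $\varepsilon$ of $\phi$ after $(n/\varepsilon)^C$ steps. Consequently, for rational $q$ and $e^\beta$, there is an FPRAS for $Z$ on these graphs.*

Together with [16], this locates the computational threshold of the Potts model exactly at $\beta_c(q,\Delta)$ for all integers $q,\Delta\ge3$, unless #BIS has an FPRAS.

Theorem 1 rests on an inequality of independent interest. Put
$$t=\Big(\frac{1+w}{1+w/(q-1)}\Big)^{1/2},\qquad z=\frac{t^\Delta}{q-1},\qquad z_v=\frac{t^{\deg v}}{q-1}\le z .$$
Then $1<t^2<q-1$, and $z<1$ if and only if $\beta<\beta_c(q,\Delta)$. Write $u\leftrightarrow v$ if $u$ and $v$ lie in the same cluster.

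**Theorem 2.** *For real $q\ge3$, $\beta<\beta_c(q,\Delta)$ and every $x\in\mathbb R^V$,*
$$\sum_{u,v\in V}x_ux_v\,\phi(u\leftrightarrow v)\le\frac{qz}{(1-z)^2}\sum_{v\in V}x_v^2 .$$

Thus no sequence of graphs of maximum degree $\Delta$ develops a giant cluster earlier than the random regular graph does. As a check, for $\Delta=4$ the condition reads $w<\sqrt{q-1}$, while the critical point of $\mathbb Z^2$ is $w=\sqrt q$.

**Theorem 3.** *For all but finitely many pairs of integers $q,\Delta\ge3$, and every $0<\beta<\beta_u(q,\Delta)$, the Potts Glauber dynamics has worst-case mixing time at most $n^{C(q,\Delta,\beta)}$ on every graph of maximum degree at most $\Delta$.*

This threshold is also sharp: for $\beta>\beta_u$ the mixing time on random regular graphs is exponential [9].

We do not treat $\beta=\beta_c$, real $q\in(2,3)$, or the finitely many exceptional pairs in Theorem 3. The exponents are not optimised.

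### Method

Section 3 bounds Potts connection probabilities by correlations of a height function, whose confining potential vanishes exactly at $\beta_c$. The first step of the comparison is related to the rank-two approximation of [2]. The last step is a Fourier-positivity argument in the spirit of Fröhlich and Park [14].

Theorem 2 does not by itself make all clusters small. In Section 4 we adapt Hutchcroft's ghost-field argument [21] to show that it forces them to have logarithmic tree-depth.

Section 5 joins configurations of small tree-depth by paths of polynomial congestion. As in [23], only typical configurations need to be controlled. Extremal initial states and weak Poincaré inequalities are used in a similar way in [15, 17, 20]. Section 6 proves Theorem 3 and is not needed for Theorems 1 and 2.

## 2. Preliminaries

For $H\subseteq E$, let $\phi_H$ be the random-cluster measure on $(V,H)$. We use the following standard facts for $q\ge1$ [18].

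- $\phi_H$ is *monotonic*: the conditional probability that an edge is open, given the states of any set of other edges, is increasing in those states. Given all other edges, this probability is $w/(w+q)$ or $w/(w+1)$.
- $\phi_H(\,\cdot\mid e\text{ closed})=\phi_{H-e}$.
- $\phi$ is stochastically increasing in $w$, and $w\frac{d}{dw}\phi(f)=\sum_e\operatorname{Cov}(f,\mathbf 1_{e\in\omega})$.

We also use the OSSS inequality for monotonic measures, due to Duminil-Copin, Raoufi and Tassion [12], in the form of [21, Theorem 2.2]. Let $f,g$ be $\{0,1\}$-valued with $f$ increasing. If a decision tree computes $g$ and queries the edge $e$ with probability $\delta_e$, then
$$\operatorname{Cov}(f,g)\le\sum_e\delta_e\operatorname{Cov}(f,\mathbf 1_{e\in\omega}).\tag{2}$$

For $U\subseteq V$, let $E(U)$ be the set of edges inside $U$. For real $r\ge1$, let $Z_r(U)$ be the partition function of $G[U]$ with cluster weight $r$. Adding an isolated vertex multiplies it by $r$. Adding an edge multiplies it by at least $1+w/r$, because opening an edge destroys at most one cluster. So if $v\notin U$ has $j$ neighbours in $U$, then
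$$Z_r(U\cup\{v\})\ge r\,(1+w/r)^j\,Z_r(U).\tag{3}$$

The next lemma is a standard entropy argument; compare [24].

**Lemma 4.** *Let $P=\frac1N\sum_{i=1}^NP_i$, where $P_i$ resamples coordinate $i$ from a positive probability measure $\pi$ given the other coordinates. Let $f_s$ be the density with respect to $\pi$ of the chain at time $s$, started at $x_0$. For every $T\ge1$ there is $s<T$ with*
$$\sum_i\pi|f_s-P_if_s|\le N\sqrt{2\log(1/\pi(x_0))/T}.$$

*Proof.* Relative entropy satisfies $\mathrm{KL}(\nu\|\pi)=\mathrm{KL}(\nu P_i\|\pi)+\mathrm{KL}(\nu\|\nu P_i)$. By convexity, one step from $\nu$ lowers $\mathrm{KL}(\cdot\|\pi)$ by at least $\frac1N\sum_i\mathrm{KL}(\nu\|\nu P_i)$. The total decrease is at most $\log(1/\pi(x_0))$. Take the step with the smallest decrease, and apply Pinsker's inequality and Cauchy–Schwarz. ∎

## 3. A height function, and the proof of Theorem 2

Put $a=w/(q-2)$. Since $z_v\le z<1$, we may define a probability measure on $h\in\mathbb Z^V$ by
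$$\mathsf P(h)\ \propto\ \prod_{uv\in E}\Big(t^{-|h_u-h_v|}+a\mathbf 1_{h_u=h_v}\Big)\prod_{v\in V}z_v^{|h_v|}.\tag{4}$$
Theorem 2 follows by combining the next two propositions, since it suffices to treat $x\ge0$.

**Proposition 5.** *For every $x\in\mathbb R^V$, $\ \mathsf E\langle x,h\rangle^2\le\frac{2z}{(1-z)^2}\|x\|_2^2$.*

**Proposition 6.** *For all $u,v\in V$, $\ \frac2q\,\phi(u\leftrightarrow v)\le\mathsf E[h_uh_v]$.*

*Proof of Proposition 5.* For $0<s<1$, the Poisson kernel
$$P_s(\theta)=\sum_{j\in\mathbb Z}s^{|j|}e^{ij\theta}=\frac{1-s^2}{|1-se^{i\theta}|^2}$$
is positive. Hence $j\mapsto t^{-|j|}+a\mathbf 1_{j=0}$ and $j\mapsto(z_v/z)^{|j|}$ are even positive-definite functions on $\mathbb Z$. Products of positive-definite functions are positive definite. So the weight in (4) equals
$$\prod_vz^{|h_v|}\int e^{i\langle\theta,h\rangle}\,d\mathfrak m(\theta)$$
for a finite positive measure $\mathfrak m$ on the torus, invariant under $\theta\mapsto-\theta$. Therefore
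$$\mathsf E\cos\langle x,h\rangle=\frac{\int\frac12\big[\prod_vP_z(\theta_v+x_v)+\prod_vP_z(\theta_v-x_v)\big]\,d\mathfrak m}{\int\prod_vP_z(\theta_v)\,d\mathfrak m}.$$
We have $(\log P_z)''(\theta)=-2\sum_{j\ge1}jz^j\cos j\theta\ge-B$, where $B=2z/(1-z)^2$. Thus $\sqrt{P_z(\theta+y)P_z(\theta-y)}\ge e^{-By^2/2}P_z(\theta)$. The AM–GM inequality now gives $\mathsf E\cos\langle x,h\rangle\ge e^{-B\|x\|_2^2/2}$. Replace $x$ by $\epsilon x$ and compare second-order terms as $\epsilon\to0$. ∎

For Proposition 6 we sum out the absolute values of the nonzero heights. Put $\alpha=1/(q-1)\le\frac12$. For integers $i,j\ge1$, set
$$\lambda(i)=(q-2)\alpha^i,\qquad\kappa(i,j)=t^{2\min(i,j)}(1+a\mathbf 1_{i=j})>1.$$
Then $\lambda$ is a geometric probability distribution, and $\lambda(\{i>s\})=\alpha^s$. Let $(\xi_v)_{v\in V}$ be independent with law $\lambda$, and define
$$I(\omega)=\mathbb E\prod_{uv\in\omega}\frac{\kappa(\xi_u,\xi_v)-1}{w}.$$

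**Lemma 7.** *$I(\omega)$ is increasing in $\omega$.*

*Proof.* For $s\ge0$ let
$$\Pi_s(i,j)=\frac{\mathbf 1_{i=j\le s}}{\lambda(i)}+\frac{\mathbf 1_{i,j>s}}{\alpha^s}.$$
This is the kernel of the orthogonal projection in $L^2(\lambda)$ onto the functions of $\min(i,s+1)$. Put $r=\alpha t^2<1$. The identity $t^2(1+\alpha w)=1+w$ gives $w(1-r)=t^2-1$. Hence
$$w\sum_{s\ge0}(1-r)r^s\,\Pi_s(i,j)=\mathbf 1_{i=j}\frac{wr^i}{\lambda(i)}+(t^2-1)\sum_{s<\min(i,j)}t^{2s}=\kappa(i,j)-1 .$$
So $I(\omega)$ is the average of $\mathbb E\prod_{uv\in\omega}\Pi_{s_{uv}}(\xi_u,\xi_v)$ over independent geometric labels $(s_e)_{e\in E}$. It suffices to prove monotonicity for fixed labels.

For $l\ge1$ let $\chi_l(i)=\mathbf 1_{i>l}-\alpha\mathbf 1_{i\ge l}$. This function has mean zero and is supported on $\{i\ge l\}$. On that set, every $\chi_{l'}$ with $l'<l$ equals the positive constant $1-\alpha$. Thus $1,\chi_1,\dots,\chi_s$ is an orthogonal basis of the range of $\Pi_s$, and
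$$\Pi_s(i,j)=1+\sum_{l=1}^s\frac{\chi_l(i)\chi_l(j)}{\|\chi_l\|^2}.\tag{5}$$

Every finite product of the $\chi_l$ has nonnegative mean. Indeed, suppose the largest index occurs $b$ times. Then the mean is a positive multiple of $\alpha(1-\alpha)^b+(1-\alpha)(-\alpha)^b$, which is nonnegative because $\alpha\le\frac12$.

Expand $\mathbb E\prod_{uv\in\omega}\Pi_{s_{uv}}(\xi_u,\xi_v)$ using (5). Each term factorises over the vertices, so it is nonnegative. Adding an edge to $\omega$ keeps all existing terms and adds new ones. ∎

*Proof of Proposition 6.* Let $\mathcal L=\{(S,\omega):S\subseteq V,\ \omega\subseteq E(S)\}$. This is a finite distributive lattice under inclusion. Write $k(S,\omega)$ for the number of components of the graph $(S,\omega)$, and put
$$M(S,\omega)=2^{k(S,\omega)}\,w^{|\omega|}\,(q-2)^{|V\setminus S|}\,(1+a)^{|E(V\setminus S)|}.$$
The functions $k(S,\omega)=k(\omega)-|V\setminus S|$ and $|E(V\setminus S)|$ are supermodular. So $M$ is log-supermodular, and its normalisation $\bar M$ satisfies the FKG inequality [13]: increasing functions on $\mathcal L$ are positively correlated. Let $\mathcal A$ be the increasing event that $u$ and $v$ lie in $S$ and are connected in $\omega$.

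*The Potts model lies below $\bar M$.* Sample from $\phi$ and mark each cluster independently with probability $2/q$. Let $(S,\omega)$ be the union of the marked clusters. Its weight is
$$2^{k(S,\omega)}w^{|\omega|}Z_{q-2}(V\setminus S)=M(S,\omega)\cdot\frac{Z_{q-2}(V\setminus S)}{(q-2)^{|V\setminus S|}(1+a)^{|E(V\setminus S)|}}.$$
By (3) with $r=q-2\ge1$, the last factor is decreasing in $S$. The FKG inequality gives $\frac2q\phi(u\leftrightarrow v)\le\bar M(\mathcal A)$.

*The height function lies above $\bar M$.* In (4), move a factor $t^{|h_v|}$ from each vertex $v$ to each incident edge, and multiply every vertex weight by $q-2$. A vertex then has weight $q-2$ if $h_v=0$, and $\lambda(|h_v|)$ otherwise. An edge $xy$ has weight
$$\begin{cases}1+a&\text{if }h_x=h_y=0,\\ \kappa(|h_x|,|h_y|)&\text{if }h_xh_y>0,\\ 1&\text{otherwise.}\end{cases}$$

Let $S=\{v:h_v\ne0\}$. Given $h$, put each edge $xy$ with $h_xh_y>0$ into $\omega$ independently, with probability $1-1/\kappa(|h_x|,|h_y|)$. In the joint weight, an open edge contributes $\kappa-1$ and forces equal signs. A closed edge meeting $S$ contributes $1$.

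Given $|h|$ and $\omega$, the signs of the components of $(S,\omega)$ are therefore independent and uniform. Hence
$$\mathsf E[h_uh_v]=\mathsf E\big[|h_u||h_v|\mathbf 1_{\mathcal A}\big]\ge\mathsf P(\mathcal A).$$
Summing over signs and absolute values shows that $(S,\omega)$ has weight $M(S,\omega)I(\omega)$. In particular, $I$ is finite. Lemma 7 and the FKG inequality give $\mathsf P(\mathcal A)\ge\bar M(\mathcal A)$. ∎

## 4. Clusters have logarithmic tree-depth

Fix a total order $\prec$ on $V$. Call $x$ an *ancestor* of $u$ in $\omega$ if some open path from $u$ to $x$ has $x$ as its largest vertex. Let $\operatorname{Anc}(u)$ be the set of ancestors of $u$. It contains $u$ and is increasing in $\omega$. Put
$$\Omega_\ell=\{\omega\subseteq E:\ |\operatorname{Anc}(u)|\le\ell\text{ for all }u\in V\}.$$
This is a decreasing event. Its members have tree-depth at most $\ell$, although we use only the definition.

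**Proposition 8.** *Let $q\ge3$ and $\beta<\beta'<\beta_c(q,\Delta)$. Let $w'=e^{\beta'}-1$, and let $D$ be the constant of Theorem 2 at $\beta'$. There is an order on $V$ such that, for all integers $\ell\ge8D$,*
$$\phi(\Omega_\ell^c)\le n\,(w/w')^{\ell/(4D)}.$$

*Proof.* Write $\phi_s$ for the measure with edge weight $s$. Apply Theorem 2 to the indicator of a nonempty set $U\subseteq V$. It shows that $U$ contains a vertex $u$ with $\sum_{x\in U}\phi_{w'}(u\leftrightarrow x)\le D$. Start from $U=V$, remove such vertices one at a time, and list them in increasing order. Every ancestor $x$ of $u$ satisfies $x\succeq u$, so
$$\phi_s\big(|\operatorname{Anc}(u)|\big)\le D\qquad\text{for all }u\in V,\ s\le w'.\tag{6}$$

Fix $u$ and $s\in[w,w']$, and let $f$ be the indicator of $|\operatorname{Anc}(u)|>\ell$. For $\Gamma\subseteq V$, let $g_\Gamma$ be the indicator that $u$ has an ancestor in $\Gamma$. To compute $g_\Gamma$, explore for each $x\in\Gamma$ the cluster of $x$ in the subgraph induced by $\{y:y\preceq x\}$. An edge is queried only if one of its endpoints has an ancestor in $\Gamma$.

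Now let $\Gamma$ contain each vertex independently with probability $1/\ell$. By (6), the average over $\Gamma$ of each $\delta_e$ is at most $2D/\ell$. The average of $\operatorname{Cov}(f,g_\Gamma)$ is at least
$$(1-e^{-1}-D/\ell)\,\phi_s(f)\ge\tfrac12\phi_s(f).$$
Averaging (2) over $\Gamma$ therefore gives
$$s\frac{d}{ds}\phi_s(f)\ge\frac{\ell}{4D}\,\phi_s(f).$$
Integrate from $w$ to $w'$, use $\phi_{w'}(f)\le1$, and sum over $u$. ∎

## 5. Paths of low congestion, and the proof of Theorem 1

For a function $f$ on edge sets, put
$$\|\nabla f\|=\sum_{\omega}\phi(\omega)\sum_{e\in E}|f(\omega)-f(\omega\triangle\{e\})|.$$

**Proposition 9.** *Let $q\ge1$. For every order on $V$, every $\ell\ge1$ and every probability measure $\nu=f\phi$,*
$$\|\nu-\phi\|_{\rm TV}\le\nu(\Omega_\ell^c)+\phi(\Omega_\ell^c)+2m^2(1+w)\,q^{3\ell}\,\|\nabla f\|.$$

The proof uses the following *exploration* of a configuration $\omega\subseteq H$, where $H\subseteq E$. The edges of $H$ are revealed one at a time. A vertex is *active* if it meets both a revealed open edge and an unrevealed edge of $H$. If there is an active vertex, reveal one unrevealed edge at the smallest active vertex. Otherwise reveal any unrevealed edge. Ties are broken by a fixed rule, and the first edge may be prescribed.

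**Lemma 10.** *If $\omega\in\Omega_\ell$, at most $\ell$ vertices are active at any time.*

*Proof.* We show by induction that the active set is contained in $\operatorname{Anc}(u)$ for some $u$. If the active set is empty, then after the next step it is contained in the two endpoints of an open edge. Both are ancestors of the smaller one.

Otherwise let $x$ be the smallest active vertex. For any active $y$, concatenate the paths witnessing $x,y\in\operatorname{Anc}(u)$. This gives an open walk from $x$ to $y$ with largest vertex $y$. So the active set is contained in $\operatorname{Anc}(x)$.

Revealing an edge $xx'$ can add only $x'$ to the active set, and only if the edge is open. If $x'\succ x$, then $x'\in\operatorname{Anc}(x)$. If $x'\prec x$, then $\operatorname{Anc}(x)\cup\{x'\}\subseteq\operatorname{Anc}(x')$. ∎

**Lemma 11.** *Let $\eta\subseteq F\subseteq H$, and suppose that at most $\ell$ vertices meet both $\eta$ and $H\setminus F$. Given $\omega\cap F=\eta$, the law of $\omega\setminus F$ under $\phi_H$ is pointwise within a factor $q^\ell$ of $\phi_{H\setminus F}$.*

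*Proof.* Represent an edge $xy$ by $\mathbf 1_x-\mathbf 1_y\in\mathbb R^V$, so that the span of $\omega$ has dimension $n-k(\omega)$. For $\zeta\subseteq H\setminus F$,
$$k(\eta\cup\zeta)=k(\eta)+k(\zeta)-n+\dim(\operatorname{span}\eta\cap\operatorname{span}\zeta).$$
Vectors in the intersection are supported on the shared vertices, so its dimension lies in $[0,\ell]$. The conditional law is therefore $\phi_{H\setminus F}$ reweighted by a function with values in $[1,q^\ell]$. ∎

**Lemma 12.** *Let $e\in H\subseteq E$. There is a random sequence $W_0\supseteq W_1\supseteq\dots\supseteq W_{|H|}$, with consecutive terms differing in at most one edge, such that $W_0\sim\phi_H$, $W_{|H|}\sim\phi_{H-e}$, and for all $j$ and $\zeta$,*
$$\mathbb P(W_j=\zeta,\ W_0\in\Omega_\ell)\le(1+w)\,q^{2\ell}\,\phi_H(\zeta).$$

*Proof.* Generate $X\sim\phi_H$ and $X'\sim\phi_H(\,\cdot\mid e\text{ closed})$ edge by edge, following the exploration of $X$ with first edge $e$. In each configuration, draw the next edge from its conditional law given that configuration's revealed edges. Use the same uniform variable for both.

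The next edge is always determined by the past. So, given the joint history, the unrevealed part of each configuration has its correct conditional law. Monotonicity gives $X'\subseteq X$.

Let $F_j$ be the set of the first $j$ revealed edges, and put
$$W_j=(X'\cap F_j)\cup(X\setminus F_j).$$
Only the probability bound needs proof, and it is trivial for $j=0$.

For $j\ge1$, consider a history $(F_j,\,X\cap F_j,\,X'\cap F_j)$ in which $X$ has at most $\ell$ active vertices. Since $X'\cap F_j\subseteq X\cap F_j$, Lemma 11 applies to both configurations. Given this history, the law of $X\setminus F_j$ is at most $q^{2\ell}$ times the law of $X'\setminus F_j$. Hence the law of $W_j$ is at most $q^{2\ell}$ times the law of $X'$.

By Lemma 10, these histories cover the event $X\in\Omega_\ell$. Summing over them gives the bound $q^{2\ell}\phi_{H-e}(\zeta)$. Finally, $\phi_H(e\text{ closed})\ge1/(1+w)$. ∎

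*Proof of Proposition 9.* Let $X,Y\sim\phi$ be independent. We join them by a random path.

Explore $Y$ with $H=E$, revealing the edges $e_1,\dots,e_m$. Put $F_i=\{e_1,\dots,e_i\}$, $\eta_i=Y\cap F_i$ and $H_i=E\setminus F_i$. Set $X^0=X$. Given $Y$ and $X^i$, sample the sequence $(W^i_j)_j$ of Lemma 12 for $(H_i,e_{i+1})$, conditioned on $W^i_0=X^i$. Let $X^{i+1}$ be its last term.

By induction, given $Y$ we have $X^i\sim\phi_{H_i}$, so $(W^i_j)_j$ has the law described in Lemma 12. Also $X^i\subseteq X$.

List the configurations $\eta_i\cup W^i_j$ in lexicographic order of $(i,j)$, for $0\le i<m$, and append $Y$. This is a path from $X$ to $Y$. It has at most $2m^2$ steps, and each step changes at most one edge.

Let $\mathcal G=\{X,Y\in\Omega_\ell\}$. On $\mathcal G$ we have $X^i\in\Omega_\ell$, and the history $(F_i,\eta_i)$ has at most $\ell$ active vertices. Summing over such histories and using Lemmas 12 and 11 gives
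$$\begin{aligned}\mathbb P(\eta_i\cup W^i_j=\omega,\ \mathcal G)&\le(1+w)q^{2\ell}\sum_{(F_i,\eta_i)}\mathbb P(F_i,\eta_i)\,\mathbf 1_{\omega\cap F_i=\eta_i}\,\phi_{H_i}(\omega\setminus F_i)\\&\le(1+w)q^{3\ell}\sum_{(F_i,\eta_i)}\mathbb P(F_i,\eta_i)\,\mathbb P(Y=\omega\mid F_i,\eta_i)\\&\le(1+w)q^{3\ell}\phi(\omega).\end{aligned}$$
The triangle inequality along the path now yields
$$\mathbb E\big[|f(X)-f(Y)|\mathbf 1_{\mathcal G}\big]\le2m^2(1+w)q^{3\ell}\|\nabla f\|.$$
By Jensen's inequality,
$$\|\nu-\phi\|_{\rm TV}=\mathbb E(1-f(Y))^+\le\mathbb E(f(X)-f(Y))^+.$$
The contribution of $\mathcal G^c$ is at most $\mathbb E[f(X)\mathbf 1_{\mathcal G^c}]$. By independence, this is at most $\nu(\Omega_\ell^c)+\phi(\Omega_\ell^c)$. ∎

*Proof of Theorem 1.* Fix $\beta'\in(\beta,\beta_c)$. Proposition 8 gives an order and an $\ell=O(\log(n/\varepsilon))$ with $\phi(\Omega_\ell^c)\le\varepsilon/4$. The order is used only in the analysis.

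Let $\nu_s=f_s\phi$ be the law of the dynamics at time $s$. The dynamics is monotone and starts from the minimal state, so $\nu_s$ is stochastically dominated by $\phi$. Thus $\nu_s(\Omega_\ell^c)\le\varepsilon/4$ for all $s$.

Resampling an edge flips it with probability at least $b=\min\{w/(w+q),\,1/(1+w)\}$. Hence $\|\nabla f\|\le b^{-1}\sum_e\phi|f-P_ef|$. Also $\phi(\emptyset)\ge e^{-\beta m}$.

The distance to stationarity is nonincreasing in time, so Lemma 4 and Proposition 9 give
$$\|\nu_T-\phi\|_{\rm TV}\le\frac\varepsilon2+\frac{2m^3(1+w)q^{3\ell}}{b}\sqrt{\frac{2\beta m}{T}} .$$
Since $q^{3\ell}=(n/\varepsilon)^{O(1)}$, this proves the first claim.

For counting, enumerate the edges as $e_1,\dots,e_m$. Then
$$Z=q^n\prod_{i=1}^m\phi_{\{e_1,\dots,e_i\}}(e_i\text{ closed})^{-1}.$$
Each of these probabilities is at least $1/(1+w)$ and concerns a graph of maximum degree at most $\Delta$. Polynomially many runs of the dynamics estimate all of them to relative error $\varepsilon/(4m)$, with probability at least $3/4$. This is an FPRAS. ∎

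## 6. Arbitrary initial states: proof of Theorem 3

In this section $q\ge3$ is an integer and $\beta<\beta_u$. We show that every nearly stationary law has small clusters, and then apply Proposition 9. This is the shattering–escape strategy used on random graphs in [4]. The new point is to carry it out on arbitrary graphs.

We use three classical results [18, 19].

- **Holley's criterion.** Comparison of single-site conditional probabilities at ordered boundary conditions implies stochastic domination.
- **Griffiths' inequalities.** In a ferromagnetic Ising model with nonnegative fields, expectations of products of spins are nonnegative and increasing in the fields.
- **The Lee–Yang theorem.** A ferromagnetic Ising partition function is nonzero when all activities have modulus less than $1$.

Let $S=\sigma^{-1}(1)$. Let $\mu_B^\eta$ be $\mu$ conditioned to equal $\eta$ outside $B$, and let $A^{+r}$ be the set of vertices within distance $r$ of $A$.

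Put $\gamma=1+w/(q-1)$ and $K=\sqrt{(1+w)\gamma}$, and note that $\gamma\ge e^{\beta/(q-1)}$. Consider the Ising model with weight
$$K^{\#\{\text{edges not cut by }S\}}\prod_{v\in S}z_v.$$
Let $\pi_B^+$ be this model on $G$ conditioned on $S\supseteq V\setminus B$. Let $\pi_\Lambda$ be the model on $G[\Lambda]$ with the same activities $z_v$. In the model on $G$, if $v$ has $j$ neighbours in $S$, the conditional odds of $v\in S$ are
$$z_vK^{2j-\deg v}=\frac{(1+w)^j}{(q-1)\gamma^{\deg v-j}}\le\frac{e^{\beta(qj-\deg v)/(q-1)}}{q-1}.\tag{7}$$

### 6.1 Screening of boundary conditions

**Lemma 13.** *The law of $S\cap B$ under $\mu_B^\eta$ is stochastically dominated by its law under $\pi_B^+$.*

*Proof.* We first reduce to $\eta\equiv1$. Contract $V\setminus B$ to a vertex $o$. For $\eta\equiv1$, the Edwards–Sokal edges have the random-cluster law of the contracted graph. For general $\eta$, this law is conditioned on the decreasing event that no open path joins boundary vertices of different colours.

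Reveal the cluster of $o$ in the unconditioned configuration edge by edge, and generate the conditioned configuration with the same uniform variables. By FKG and monotonicity, the conditioned configuration stays below. When the cluster is complete, the decreasing event is decided and the two remainders have the same law. Give them the same edges and colours. Under $\eta\equiv1$, every vertex of the revealed cluster has colour $1$. So $\eta\equiv1$ makes $S\cap B$ stochastically largest.

For $\eta\equiv1$, the weight of $S$ is $(1+w)^{|E(S)|}Z_{q-1}(B\setminus S)$. By (3), the conditional odds of $v\in S$ are at most the Ising odds in (7). Those are increasing in $j$, so Holley's criterion applies. ∎

The next proof uses a loop-series decomposition (compare [8]), centred at a supersolution of the tree recursion.

**Lemma 14.** *There is $r=r(q,\Delta,\beta)$ with the following property. For $\Lambda\subseteq V$ and $B=\Lambda^{+r}$, the law of $S\cap\Lambda$ under $\pi_B^+$ has a density with respect to $\pi_\Lambda$ that is a polynomial with nonnegative coefficients in the spins $s_v=1-2\cdot\mathbf 1_{v\in S}$.*

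*Proof.* Let $\psi(x)=(Kx+1)/(x+K)$. This function is increasing, with $\psi(1)=1$ and $\psi(\infty)=K$. Substituting $x=tR/(q-1)$ in (1) gives $z\psi(x)^{\Delta-1}<x$ for all $x\ge1$. In particular $z<1$.

Hence the sequence $y_0=\infty$, $y_{i+1}=\max\{1,z\psi(y_i)^{\Delta-1}\}$ decreases to $1$, and reaches $1$ at some finite index $r$. Put $x_v=y_{\operatorname{dist}(v,V\setminus B)}$, with $y_\infty=1$. Then $x_v=1$ on $\Lambda^{+1}$. For $u\in B$ and any set $N$ of at most $\Delta-1$ neighbours of $u$,
$$z_u\prod_{v\in N}\psi(x_v)\le x_u.\tag{8}$$

For $i,j\in\{0,1\}$ and $x,y>0$, direct calculation gives
$$K^{\mathbf 1_{i=j}}=\frac{(K+x)(K+y)\,\psi(y)^i\psi(x)^j+(K^2-1)xy\,(-1/x)^i(-1/y)^j}{K+x+y+Kxy}.$$
Apply this to every edge $uv\in E(B)\setminus E(\Lambda)$, with $(x,y,i,j)=(x_u,x_v,\mathbf 1_{u\in S},\mathbf 1_{v\in S})$, and expand the product. An edge from $u\in B$ to $v\notin B$ contributes $\psi(x_v)^{\mathbf 1_{u\in S}}$.

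In each term of the expansion, a vertex $u\in\Lambda$ receives a factor $1$ or $s_u$. The vertices of $B\setminus\Lambda$ decouple. Summing over the state of such a vertex $u$ gives
$$1+z_u(-1/x_u)^{l}\prod_{v\in N}\psi(x_v).$$
Here $l$ counts the edges at $u$ where the second summand was chosen, and $N$ consists of the remaining neighbours. This is positive if $l=0$, and nonnegative by (8) if $l\ge1$. ∎

### 6.2 A local estimate

Given $\delta>0$, call $v$ *heavy* if it has more than $\deg(v)/q+2\delta\Delta$ neighbours in $S$, and *light* otherwise. Call a vertex set *separated* if its pairwise distances are at least $3$. Let $\mathcal E(A,W)$ be the event that every vertex of $A$ is light and lies in $S$, and every vertex of $W$ is heavy.

**Lemma 15.** *For all but finitely many pairs $(q,\Delta)$ and every $\beta<\beta_u$, there are $\delta,\rho>0$, $\xi\ge0$ and $r'$, independent of $G$, such that:*

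1. *$\mu_B^\eta(\mathcal E(A,W))\le\rho^{|A|}\xi^{|W|}$ for all $A$, all separated $W$ and all $\eta$, where $B=(A\cup W)^{+r'}$;*
2. *the matrix $\begin{pmatrix}\Delta\beta\rho&\Delta^6\rho\\ \Delta^6\xi&\Delta^6\xi\end{pmatrix}$ has spectral radius less than $1$.*

*Proof.* We treat two cases, which together omit only finitely many pairs.

**Case 1: $q$ exceeds an absolute constant, and $\Delta\ge3$ is arbitrary.** At $\beta_*=\frac{7\log q}{4\Delta}$ we have $w\le q$. For $R=1+18q$ and large $q$,
$$F(R)\ge(1+0.9w)^{\Delta-1}\ge e^{0.9\beta_*(\Delta-1)}\ge q^{1.05}>R.$$
Since $F(R)$ increases with $\beta$, this gives $\beta_u\le\beta_*$. So for $\beta<\beta_u$ we have $z\le q^{7/8}/(q-1)$, and $\Delta\beta z<1$ for large $q$.

Take $\delta=1$, so that no vertex is heavy, and take $\xi=0$, $\rho=z$, $r'=r$. By Lemma 14 with $\Lambda=A$, the weight of $S\cap A$ under $\pi_B^+$ is $\prod_{v\in S\cap A}z_v$ times a polynomial in $s$ with nonnegative coefficients. Such a polynomial is largest at $s\equiv1$. Hence $\pi_B^+(A\subseteq S)\le z^{|A|}$, and Lemma 13 finishes this case.

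**Case 2: $q$ is fixed and $\Delta$ is large in terms of $q$.** Let
$$g_b(y)=\big[1+(q-1)e^{-b(qy-1)/(q-1)}\big]^{-1},\qquad b_c=\tfrac{2(q-1)}{q-2}\log(q-1).$$
The function $g_{b_c}$ fixes $1/q$ and $1/2$ and is strictly convex between them. So its slope at $1/2$ exceeds $1$, and there are $b<b_c$ and $y\in(\frac12,1)$ with $g_b(y)>y$.

For $\beta=b/\Delta$ and $R=(q-1)y/(1-y)$, we have $F(R)\to e^{b(qy-1)/(q-1)}>R$ as $\Delta\to\infty$. Thus $\beta_u\le b/\Delta$ for large $\Delta$. Consequently, for $\beta<\beta_u$,
$$z\le z_*:=\frac{e^{b(q-2)/(2q-2)}}{q-1}<1.$$

Write $g=g_b$. Since $g(1/2)<1/2$, convexity gives $\theta<1$ with
$$g(y)-1/q\le\theta\,(y-1/q)\quad\text{on }[1/q,1/2].\tag{9}$$
In particular $b/q=g'(1/q)<1$. Choose $\delta,\epsilon\in(0,1)$ so that $\rho:=g(1/q+2\delta)^{1-\epsilon}<1/b$.

*Light vertices.* Suppose $v$ has $j$ neighbours of colour $1$. By AM–GM, the right side of (7) also bounds the Potts odds of $\sigma_v=1$ given all other spins. So a light vertex has conditional probability at most $g(1/q+2\delta)$ of colour $1$.

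Changing a spin away from $1$ preserves the event $\mathcal H$ that all of $A$ is light. Therefore, for $v\in A$,
$$\mu_B^\eta(\sigma_v=1,\ \mathcal H\mid\sigma_{V-v})\le g(1/q+2\delta)\,\mu_B^\eta(\mathcal H\mid\sigma_{V-v}).$$
Applying this to each vertex of $A$ in turn gives
$$\mu_B^\eta(\mathcal E(A,W))\le g(1/q+2\delta)^{|A|}.\tag{10}$$

*Heavy vertices.* Let $\Lambda=(A\cup W)^{+r_1}$ and $r'=r_1+r$, with $r_1$ chosen below. For $N\subseteq\Lambda$, the Lee–Yang theorem shows that $\zeta\mapsto\pi_\Lambda(\zeta^{|S\cap N|})$ has no zeros in $|\zeta|<1/z_*$. Factoring this polynomial gives
$$\frac{d^2}{d\tau^2}\log\pi_\Lambda\big(e^{\tau|S\cap N|}\big)\le C_q|N|\qquad\text{for }0\le\tau\le\tau_0:=\tfrac12\log(1/z_*).\tag{11}$$

Under $\pi_\Lambda$, all marginals $\pi_\Lambda(v\in S)$ are at most $1/2$, by Griffiths' first inequality. Suppose that $v$ and its neighbours lie in $\Lambda$, and that the neighbours have marginals at most $y\in[1/q,1/2]$. The number $j$ of neighbours in $S$ has mean at most $y\deg v$. By (11), its variance is at most $C_q\Delta$.

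The bound on the conditional probability of $v\in S$ given by (7) is increasing and $O_q(1/\Delta)$-Lipschitz in $j$. So $v$ has marginal at most $g(y)+O_q(\Delta^{-1/2})$. Iterate this using (9). For $r_1$ and $\Delta$ large in terms of $q$, all marginals are at most $1/q+\delta$ on the set $N$ of neighbours of $W$.

Multiplying the activities on $N$ by $e^\tau$, with $0\le\tau\le\tau_0$, keeps them below $1$. By Griffiths' inequalities, this cannot increase the expectation of the density in Lemma 14. Together with Lemma 13 and (11), we obtain
$$\mu_B^\eta\big(e^{\tau|S\cap N|}\big)\le\pi_B^+\big(e^{\tau|S\cap N|}\big)\le\pi_\Lambda\big(e^{\tau|S\cap N|}\big)\le e^{\tau(1/q+\delta)|N|+C_q\tau^2|N|}.$$

The neighbourhoods of the vertices of $W$ are disjoint, and $|N|\le\Delta|W|$. If all of $W$ is heavy, then $|S\cap N|\ge|N|/q+2\delta\Delta|W|$. Markov's inequality with small $\tau$ gives
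$$\mu_B^\eta(\mathcal E(A,W))\le e^{-c_q\Delta|W|}.\tag{12}$$

The geometric mean of (10) and (12), with weights $1-\epsilon$ and $\epsilon$, proves the first claim with $\xi=e^{-\epsilon c_q\Delta}$. The second holds for large $\Delta$, because $\Delta\beta\rho\le b\rho<1$ and $\Delta^{12}\xi\to0$. ∎

### 6.3 Nearly stationary laws have small clusters

Fix parameters as in Lemma 15. From now on, $c$ and $C$ denote positive constants depending only on $q,\Delta,\beta$.

For a law $\nu=f\mu$ on colourings, put $J=\sum_v\mu|f-P_vf|$, where $P_v$ resamples the vertex $v$. Draw $\sigma\sim\nu$ and open each monochromatic edge independently with probability $p=1-e^{-\beta}\le\beta$. Let $\tilde\nu$ be the law of the resulting edge set.

Let $\operatorname{osc}_Bf(\sigma)$ be the oscillation of $f$ over the colourings that agree with $\sigma$ outside $B$. Changing one spin at a time bounds it by the sum of $\sum_v|f-P_vf|$ over those colourings. Each of them has conditional probability at least $(qe^{\beta\Delta})^{-|B|}$. Hence, for every event $\mathcal E$,
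$$\mu(\operatorname{osc}_Bf)\le C^{|B|}J,\qquad\nu(\mathcal E)\le\max_\eta\mu_B^\eta(\mathcal E)+C^{|B|}J.\tag{13}$$

**Lemma 16.** *For every $L\ge1$, $\ \tilde\nu(\text{some cluster has more than }L\text{ vertices})\le Cn\,(e^{-cL}+C^LJ)$.*

*Proof.* We use a tree-graph argument in the style of [1]. Since $J$ is invariant under permutations of the colours, it suffices to treat clusters of colour $1$.

A *skeleton* is a rooted tree $T$ whose nodes are distinct vertices of $G$, partitioned into a set $A$ and a separated set $W$. Adjacent nodes must be neighbours in $G$ if both lie in $A$, and within distance $5$ otherwise. The skeleton *occurs* if $\mathcal E(A,W)$ holds and its edges inside $A$ are open. By Lemma 15 and (13), this has probability at most $u(T)+C^{|T|}J$, where
$$u(T)=\beta^{\#\{\text{edges of }T\text{ inside }A\}}\rho^{|A|}\xi^{|W|}.$$

Consider a cluster of colour $1$ with at least $(\Delta^2+1)k$ vertices. Take as nodes its light vertices and a maximal separated set of its heavy vertices. Every heavy vertex of the cluster is within distance $2$ of a chosen one. So there are at least $k$ nodes, and they are connected by the allowed adjacencies, using only open edges between light nodes. Hence some skeleton with exactly $k$ nodes occurs.

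For $0<x\le1$, let $c_x(T)=\sum_Mx^{|M|}$, summed over the node sets $M$ that contain all childless nodes of $T$. Every nonempty node set spans a unique subtree containing the root. So the sum of $c_x(T')$ over the subtrees $T'$ of $T$ containing the root equals $(1+x)^{|T|}-1$.

If $T$ occurs, so do all these subtrees. There are at most $nC^k$ skeletons with at most $k$ nodes. Therefore
$$\big((1+x)^k-1\big)\,\mathbb P(\text{a skeleton with }k\text{ nodes occurs})\le\sum_Tc_x(T)u(T)+nC^kJ.$$

It remains to show that the last sum is at most $Cn$ for some $x>0$. Suppose $Y_1$ and $Y_2$ bound the sums over skeletons of depth at most $j$ with a given root, lying in $A$ and in $W$ respectively. A ball of radius $5$ has at most $\Delta^6$ vertices. So for depth at most $j+1$ we have the bounds
$$\rho\big[(1+x)(1+\beta Y_1)^\Delta(1+Y_2)^{\Delta^6}-1\big],\qquad\xi\big[(1+x)(1+Y_1+Y_2)^{\Delta^6}-1\big].$$
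The recursion starts from $Y=0$ at $j=-1$.

At $x=0$ this increasing map fixes $0$, and its derivative there is the matrix in Lemma 15. So it sends some small positive vector strictly below itself. The same holds for small $x>0$, and that vector then bounds all the iterates. ∎

*Proof of Theorem 3.* Let $(\sigma,\omega)$ have the equilibrium Edwards–Sokal law. The density of $\tilde\nu$ with respect to $\phi$ is $\tilde f(\omega)=\mathbb E[f(\sigma)\mid\omega]$. Put $\epsilon_1=\mathbb E|f(\sigma)-\tilde f(\omega)|$, so that
$$\|\nu-\mu\|_{\rm TV}\le\|\tilde\nu-\phi\|_{\rm TV}+\epsilon_1.$$

Recolour the clusters of $\omega$ independently, one at a time, and call the result $\sigma'$. Then $\epsilon_1\le\mathbb E|f(\sigma)-f(\sigma')|$. There are at most $n$ steps, and each intermediate colouring has law $\mu$.

The event that some cluster has more than $L$ vertices contributes at most twice its $\tilde\nu$-probability. Off that event, each step changes one of the at most $nC^L$ connected sets of size at most $L$. So (13) and Lemma 16 give
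$$\epsilon_1\le Cne^{-cL}+n^2C^LJ.$$

Next resample an edge $e$ given $\sigma$, obtaining $\omega'$. The pair $(\sigma,\omega')$ has the same law as $(\sigma,\omega)$, so $\mathbb E|\tilde f(\omega)-\tilde f(\omega')|\le2\epsilon_1$. Given $\omega$, the edge flips with probability at least $\min(1-p,p/q)$. Hence $\|\nabla\tilde f\|\le Cm\epsilon_1$.

A configuration whose clusters have at most $\ell$ vertices lies in $\Omega_\ell$, for any order. Apply Proposition 9, and apply Lemma 16 to both $\nu$ and $\mu$. This gives
$$\|\nu-\mu\|_{\rm TV}\le Cn\big(e^{-c\ell}+C^\ell J\big)+Cm^3q^{3\ell}\big(ne^{-cL}+n^2C^LJ\big).$$
Choose first $\ell$ and then $L$ to be large multiples of $\log n$. We obtain $\|\nu-\mu\|_{\rm TV}\le\frac18+n^CJ$ for every $\nu$.

Every colouring $\sigma_0$ satisfies $\log(1/\mu(\sigma_0))\le Cn$. By Lemma 4, the dynamics started at $\sigma_0$ reaches a law with $n^CJ\le\frac18$ within polynomially many steps. From then on it stays within distance $\frac14$ of $\mu$. ∎

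## References

1. M. Aizenman, C. Newman. Tree graph inequalities and critical behavior in percolation models. *J. Stat. Phys.* 36 (1984).
2. F. Bencs, M. Borbényi, P. Csikvári. Random cluster model on regular graphs. *Comm. Math. Phys.* 399 (2023).
3. A. Blanca, P. Caputo, Z. Chen, D. Parisi, D. Štefankovič, E. Vigoda. On mixing of Markov chains: coupling, spectral independence, and entropy factorization. arXiv:2103.07459.
4. A. Blanca, R. Gheissari, H. Park, X. Zhang. Rapid mixing of Potts Glauber dynamics throughout uniqueness. arXiv:2610.42059.
5. M. Bordewich, C. Greenhill, V. Patel. Mixing of the Glauber dynamics for the ferromagnetic Potts model. arXiv:1305.0776.
6. C. Borgs, J. Chayes, T. Helmuth, W. Perkins, P. Tetali. Efficient sampling and counting algorithms for the Potts model on $\mathbb Z^d$ at all temperatures. arXiv:1909.09298.
7. C. Carlson, E. Davies, N. Fraiman, A. Kolla, A. Potukuchi, C. Yap. Algorithms for the ferromagnetic Potts model on expanders. arXiv:2204.01923.
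8. M. Chertkov, V. Chernyak. Loop series for discrete statistical models on graphs. *J. Stat. Mech.* (2006).
9. A. Coja-Oghlan, A. Galanis, L. A. Goldberg, J. B. Ravelomanana, D. Štefankovič, E. Vigoda. Metastability of the Potts ferromagnet on random regular graphs. arXiv:2202.05777.
10. M. Coulson, E. Davies, A. Kolla, V. Patel, G. Regts. Statistical physics approaches to Unique Games. CCC 2020.
11. P. Cuff, J. Ding, O. Louidor, E. Lubetzky, Y. Peres, A. Sly. Glauber dynamics for the mean-field Potts model. arXiv:1204.4503.
12. H. Duminil-Copin, A. Raoufi, V. Tassion. Sharp phase transition for random-cluster and Potts models via decision trees. *Ann. of Math.* 189 (2019).
13. C. Fortuin, P. Kasteleyn, J. Ginibre. Correlation inequalities on some partially ordered sets. *Comm. Math. Phys.* 22 (1971).
14. J. Fröhlich, Y. M. Park. Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems. *Comm. Math. Phys.* 59 (1978).
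15. A. Galanis, D. Štefankovič. Low-temperature sampling via equilibrium disagreements. arXiv:2611.08416.
16. A. Galanis, D. Štefankovič, E. Vigoda, L. Yang. Ferromagnetic Potts model: refined #BIS-hardness and related results. *SIAM J. Comput.* 45 (2016).
17. R. Gheissari, A. Sinclair. Low-temperature Ising dynamics with random initializations. STOC 2022.
18. G. Grimmett. *The Random-Cluster Model.* Springer, 2006.
19. S. Friedli, Y. Velenik. *Statistical Mechanics of Lattice Systems.* Cambridge University Press, 2017.
20. B. Huang, S. Mohanty, A. Rajaraman, D. X. Wu. Weak Poincaré inequalities, simulated annealing, and sampling from spherical spin glasses. STOC 2025.
21. T. Hutchcroft. New critical exponent inequalities for percolation and the random cluster model. arXiv:1901.10363.
22. M. Jerrum, A. Sinclair. Polynomial-time approximation algorithms for the Ising model. *SIAM J. Comput.* 22 (1993).
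23. Y. Kovchegov, P. T. Otto. Rapid mixing of Glauber dynamics of Gibbs ensembles via aggregate path coupling and large deviations methods. arXiv:1312.6728.
24. K. Liu, S. Mohanty, P. Raghavendra, A. Rajaraman, D. X. Wu. Locally stationary distributions: a framework for analyzing slow-mixing Markov chains. FOCS 2024.
25. E. Mossel, A. Sly. Exact thresholds for Ising–Gibbs samplers on general graphs. *Ann. Probab.* 41 (2013).
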